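\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\operatorname{out}}

\allowdisplaybreaks
\begin{document}

\begin{center}
\large\bf Logarithmic law of entanglement for the Calogero--Sutherland gas at every coupling
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

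\begin{abstract}
The square root of the density of the circular $\beta$ ensemble is the ground state of the Calogero--Sutherland gas, which is interacting unless $\beta=2$. For $N$ particles and an arc $J$, put $L=\frac N\pi\sin\frac{|J|}2$. We prove the following for every $\beta>0$, uniformly in $N$ and $J$.
\begin{enumerate}
\item The von Neumann entanglement entropy of $J$ is $\frac13\log L+O((\log\log L)^3)$.
\item For every $\alpha\in(0,\infty]$, the R\'enyi entanglement entropy of order $\alpha$ is $\frac16(1+\frac1\alpha)\log L+O((\log\log L)^3)$.
\end{enumerate}
This is the logarithmic law that conformal field theory predicts for central charge one. The proof writes the ensemble as a product of two log-gases, one on each side of the cut, times the exponential of a bilinear form in their fluctuations. A change of variables within each factor then separates off an explicit Gaussian state, which carries the entanglement up to the stated error.
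\end{abstract}

\section{Introduction}

\subsection{Background}

Fix $\beta>0$. The circular $\beta$ ensemble is the law of $N$ points on the unit circle whose angles have the density
\begin{equation}\label{cbe}
\frac1{Z_N}\prod_{i<j}|e^{{\rm i}\theta_i}-e^{{\rm i}\theta_j}|^\beta .
\end{equation}
Sutherland \cite{Su} found that the square root of \eqref{cbe} is the ground state of
$$-\sum_{j=1}^N\frac{\partial^2}{\partial\theta_j^2}+\frac\beta4\Big(\frac\beta2-1\Big)\sum_{i<j}\frac1{\sin^2((\theta_i-\theta_j)/2)},$$
with the boundary behavior $|\theta_i-\theta_j|^{\beta/2}$ at collisions. This is the \emph{Calogero--Sutherland gas}. For $\beta=2$ it is equivalent to free fermions. For other $\beta$ it is a standard example of an interacting gapless quantum liquid, and its finite-size spectrum matches that of a conformal field theory with central charge $c=1$ (see \cite{KY}).

Holzhey, Larsen and Wilczek \cite{HLW}, Vidal, Latorre, Rico and Kitaev \cite{VLRK}, and Calabrese and Cardy \cite{CC} predicted a universal law for such systems. The entanglement entropy of order $\alpha$ of an interval should be
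\begin{equation}\label{cc}
\frac c6\Big(1+\frac1\alpha\Big)\log L
\end{equation}
plus a model dependent constant, where $L$ is the chord length of the interval in microscopic units. This formula is widely used to read off $c$ from numerical data. Its derivation assumes that the microscopic ground state may be replaced by the vacuum of a field theory.

The existing proofs of \eqref{cc} for microscopic models concern free particles, for which the entropy is the trace of a function of a one-body operator. Jin and Korepin \cite{JK} and Keating and Mezzadri \cite{KM} treated spin chains of this type through Toeplitz determinants. Calabrese, Mintchev and Vicari \cite{CMV} applied that approach to the gas \eqref{cbe} with $\beta=2$. Leschke, Sobolev and Spitzer \cite{LSS} proved the leading asymptotics of the R\'enyi entropies of the free Fermi gas in every dimension. External potentials were added by Pfirsch and Sobolev \cite{PS} and by M\"uller and Schulte \cite{MS}. See \cite{PaS} for a recent survey.

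For interacting chains with a spectral gap, Hastings \cite{Ha} proved that the entropy is bounded. Logarithmic growth is known for some gapless chains with combinatorial ground states, such as the Motzkin chain \cite{BCMNS}, but these are not conformally invariant. For the Calogero--Sutherland gas, Katsura and Hatsuda \cite{KH} studied a different quantity, the entanglement between two groups of particles. Cirac and Sierra \cite{CS} tested \eqref{cc} with $\alpha=2$ by Monte Carlo simulation for the lattice version of the ground state.

In this paper we prove \eqref{cc} for the Calogero--Sutherland gas:
\begin{itemize}
\item for every coupling $\beta>0$ and every order $\alpha\in(0,\infty]$;
\item for arcs on all mesoscopic and macroscopic scales.
\end{itemize}
We know of no earlier proof of \eqref{cc} for a microscopic model that cannot be mapped to free particles.

\subsection{Main result}

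For an open interval or arc $J$, let $\Sigma(J)$ be the set of finite subsets of $J$. We identify it with the disjoint union over $m\ge0$ of the sets of increasing $m$-tuples in $J$. It carries the Lebesgue measure, with mass one at the empty set.

Let $J$ be an arc of length $|J|\in(0,2\pi)$ and let $J'$ be the complementary arc. Sorting the particles of \eqref{cbe} by the arc they lie in gives a probability density on $\Sigma(J)\times\Sigma(J')$. Denote its square root by $\psi$. This is the ground state, viewed in the tensor product of the Fock spaces of $J$ and $J'$. It is also the kernel of a Hilbert--Schmidt operator from $L^2(\Sigma(J'))$ to $L^2(\Sigma(J))$.

\begin{definition}
The reduced density matrix of $J$ is $\rho_J=\psi\psi^*$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, whose sum is $1$. The entanglement entropies of $J$ are
$$S_\alpha(J)=\frac{\log\sum_j\lambda_j^\alpha}{1-\alpha}\quad(\alpha\ne1,\infty),\qquad S_1(J)=-\sum_j\lambda_j\log\lambda_j,\qquad S_\infty(J)=-\log\lambda_1 .$$
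\end{definition}

\begin{theorem}\label{main}
Suppose $\beta>0$ and $\alpha\in(0,\infty]$. There are constants $C$ and $L_0$, depending only on $\alpha$ and $\beta$, with the following property. For every $N$ and every arc $J$ with
$$L:=\frac N\pi\sin\frac{|J|}2\ge L_0,$$
we have
$$\Big|S_\alpha(J)-\frac16\Big(1+\frac1\alpha\Big)\log L\Big|\le C(\log\log L)^3 .$$
\end{theorem}

\begin{remark}
There is no upper bound on $N$ in terms of $L$. So the theorem covers the thermodynamic regime, where $N\to\infty$ first and $L$ is the mean number of particles in $J$. We do not obtain the constant term predicted in \cite{CC}.
\end{remark}

\begin{remark}
The fermionic ground state agrees with the bosonic one, up to a phase, when the particles are listed in order starting from an endpoint of $J$. It therefore gives the same $\lambda_j$.
\end{remark}

\subsection{Strategy of the proof}

Our starting point is the method by which Li \cite{Li} proved rigidity for $\beta$ ensembles with several cuts. It builds on a decoupling due to Shcherbina \cite{Sh1}; see also \cite{BG}. One fixes the number of particles in each block and replaces the interaction between blocks by its mean field, which gives a product measure. What has been removed is a bilinear form in centered linear statistics, and it is controlled by a Fourier expansion of its smooth kernel.

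Entanglement measures how far $\psi$ is from a product, so this decomposition suits our problem. There are two new difficulties. First, our blocks touch. About $\log L$ modes take part in their interaction, and their contribution has to be computed, not just bounded. Second, the eigenvalues that determine $S_\alpha$ for $\alpha\ne1$ have total weight a negative power of $L$. An approximation of $\psi$ with a small error in $L^2$ need not see them.

The proof has four steps.
\begin{enumerate}
\item We map each arc to $\R$ by the logarithmic coordinate used in field theory \cite{HLW,CW}. Then $\psi$ is a product $F_+F_-$ times the exponential of a smooth, translation invariant bilinear form in the two counting functions.
\item We attach an independent Gaussian vector to each side, which does not change the $\lambda_j$. On each side separately, we exchange this vector with the slow modes of the counting function. The exchange is a composition of three shears, like the swap gate of quantum information theory. One shear transports the particles, and we estimate its cost as in the change of variables method for log-gases \cite{Joh,Sh2,BLS}.
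\item After the exchange, the particles enter the interaction essentially through $O((\log\log L)^2)$ statistics and through the few particles very close to the endpoints. We divide the configurations into cells on which these data are almost constant.
\item On a pair of cells, the state is a product state tensored with a translated Gaussian state, multiplied by an error $e^E$. A Fourier expansion, as in \cite{Li,Sh1}, writes $E$ as a small sum of products. Multiplication by $e^E$ then changes every Schatten norm by a factor close to one. This resolves the second difficulty.
\end{enumerate}

\subsection{An application to the entanglement spectrum}

Calabrese and Lefevre \cite{CL} derived from \eqref{cc} a prediction for the number of eigenvalues of $\rho_J$ above a given level. Theorem \ref{main} proves it on the logarithmic scale.

\begin{coro}
Put $b=\frac16\log L$. As $L\to\infty$ we have $\lambda_1=e^{-b+o(b)}$ and, for each fixed $s>0$,
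$$\#\{j:\lambda_j\ge e^{-(1+s)b}\}=e^{2\sqrt s\,b+o(b)} .$$
\end{coro}
\begin{proof}
The first claim is the case $\alpha=\infty$. For $0<\alpha<\infty$ we have $\mathcal Z(\alpha):=\sum_j\lambda_j^\alpha=e^{(1/\alpha-\alpha)b+o(b)}$. The count is at most $e^{\alpha(1+s)b}\mathcal Z(\alpha)$, and $\alpha=s^{-1/2}$ gives the upper bound.

Now take $0<s'<s$, $0<\eta<s-s'$ and $\alpha=s'^{-1/2}$. The derivative of $1/\alpha-\alpha$ at this point is $-(1+s')$. By Chernoff's bound, the indices with $|b^{-1}\log\lambda_j+1+s'|\le\eta$ contribute a fraction $1-o(1)$ of $\mathcal Z(\alpha)$. So there are at least $\frac12\mathcal Z(\alpha)e^{\alpha(1+s'-\eta)b}=e^{(2\sqrt{s'}-\alpha\eta)b+o(b)}$ of them. Let $\eta\to0$ and $s'\to s$.
\end{proof}

\subsection{Structure of this paper}

Section \ref{sec:gauss} collects inequalities for singular values and analyzes the Gaussian state. Section \ref{sec:dec} decomposes $\psi$ and constructs the cells and the change of variables. Section \ref{sec:main} proves Theorem \ref{main}. The two probabilistic estimates that we need are stated in Theorem \ref{prob} and proved in Section \ref{sec:prob}.

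\section{Some results for kernels and for a Gaussian state}\label{sec:gauss}

\subsection{Singular values of kernels}

For a kernel $f\in L^2(\mathcal X\times\mathcal Y)$ and $0<p\le\infty$, let $\|f\|_p$ be the $\ell^p$ norm or quasi-norm of its singular values. Thus $\|f\|_2$ is the $L^2$ norm and $\|f\|_p$ decreases in $p$. Norms of functions will carry subscripts such as $L^\infty$ or $C^1$. If $\|f\|_2=1$, we define $S_\alpha(f)$ from the eigenvalues of $ff^*$. Then
\begin{equation}\label{renyi}
S_\alpha(f)=\frac{2\alpha}{1-\alpha}\log\|f\|_{2\alpha}\quad(\alpha\ne1,\infty),\qquad S_\infty(f)=-2\log\|f\|_\infty .
\end{equation}

Throughout, $0<q\le1$ and $q\le p\le\infty$. We use the following standard facts (see \cite{Si}, and \cite{Mc} for $p<1$).
\begin{itemize}
\item $\|\cdot\|_p^q$ is countably subadditive.
\item $\|u(a)f(a,b)v(b)\|_p\le\|u\|_{L^\infty}\|v\|_{L^\infty}\|f\|_p$. In particular, restriction to a product set does not increase $\|f\|_p$.
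\item Unitary maps acting on one variable preserve singular values, and singular values multiply under tensor products.
\end{itemize}
H\"older's inequality and $\|f\|_2\le\|f\|_{q/2}$ also give
\begin{equation}\label{interp}
\|f\|_p\le\|f\|_q\le\|f\|_{q/2}^{1/2}\,\|f\|_2^{1/2}.
\end{equation}

For a function $E$ on $\mathcal X\times\mathcal Y$, set
$$[E]_q=\inf\Big\{\sum_j\|u_j\|_{L^\infty}^q\|v_j\|_{L^\infty}^q:\ E(a,b)=\sum_ju_j(a)v_j(b)\Big\}.$$

\begin{lemma}\label{mult}
If $[E]_q\le\frac12$, then $\|(e^E-1)f\|_p^q\le2[E]_q\|f\|_p^q$.
\end{lemma}
\begin{proof}
The first two facts give $\|E'f\|_p^q\le[E']_q\|f\|_p^q$ for any $E'$. Since $[\cdot]_q$ is countably subadditive and submultiplicative, $[e^E-1]_q\le\sum_{j\ge1}[E]_q^j\le2[E]_q$.
\end{proof}

\begin{lemma}\label{blocks}
Suppose $\|f\|_2=1$, and let $\{\mathcal X_i\}$, $\{\mathcal Y_j\}$ be finite partitions of $\mathcal X$, $\mathcal Y$. Let $f_{ij}$ be the restriction of $f$ to $\mathcal X_i\times\mathcal Y_j$. Put $\pi_{ij}=\|f_{ij}\|_2^2$, $\hat f_{ij}=\pi_{ij}^{-1/2}f_{ij}$ and $\Lambda=\sum\pi_{ij}^{q/2}$. Then
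$$\Lambda^{-1}\min\|\hat f_{ij}\|_p\le\|f\|_p\le\Lambda^{1/q}\max\|\hat f_{ij}\|_p,$$
$$\min S_1(\hat f_{ij})\le S_1(f)\le\max S_1(\hat f_{ij})+2\log\Lambda,$$
where the extrema are over the pairs with $\pi_{ij}>0$.
\end{lemma}
\begin{proof}
The upper bound for $\|f\|_p$ is subadditivity. Since $1=\sum\pi_{ij}\le\Lambda\max\pi_{ij}^{1/2}$, restriction to the heaviest block gives the lower bound.

For density matrices $\rho_j$ and a probability vector $(w_j)$, the von Neumann entropy $S$ satisfies (see \cite{We})
$$\sum w_jS(\rho_j)\le S\Big(\sum w_j\rho_j\Big)\le\sum w_jS(\rho_j)-\sum w_j\log w_j .$$
Put $f_j=\sum_if_{ij}$. Apply this to $ff^*=\sum_jf_jf_j^*$, and then, after normalization, to $f_j^*f_j=\sum_if_{ij}^*f_{ij}$. We get
$$0\le S_1(f)-\sum\pi_{ij}S_1(\hat f_{ij})\le-\sum\pi_{ij}\log\pi_{ij}\le2\log\sum\pi_{ij}^{1/2}\le2\log\Lambda.\qedhere$$
\end{proof}

\begin{lemma}\label{cont}
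If $\|f\|_2=\|\tilde f\|_2=1$ and $\|f\|_1,\|\tilde f\|_1\le K$, then
$$|S_1(f)-S_1(\tilde f)|\le C(1+\log K)\|f-\tilde f\|_2$$
with an absolute constant $C$.
\end{lemma}
\begin{proof}
By Mirsky's inequality, the two sequences of singular values are within $\|f-\tilde f\|_2$ in $\ell^2$. Each sequence $(s_j)$ on the segment between them has $\sum s_j^2\le1$ and $\sum s_j\le K$. The squared $\ell^2$ norm of the gradient of $-\sum s_j^2\log s_j^2$ is at most $C\sum s_j^2(1+|\log s_j|)^2$. The terms with $s_j\ge K^{-2}$ contribute at most $C(1+\log K)^2$. Each other term is at most $Cs_j^{3/2}\le Cs_j/K$, so these contribute at most $C$.
\end{proof}

\subsection{Parameters and two operators}

From now on $C$ and $c$ denote positive constants that may depend on $\alpha,\beta,q$, and $L$ is large. We use the parameters
$$M\ge(\log L)^4,\qquad D=\lceil C_0\log M\rceil,\qquad R_1=\log L+D,$$
where $C_0\ge1$ is a constant.

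\begin{definition}
A quantity is \emph{polynomial} if it is bounded by $M^C$. It is \emph{negligible} if it is bounded by $M^Ce^{-cD}$. Here $C$ and $c$ must not depend on $C_0$, although the threshold for $L$ may. The letter $\eps$ stands for a negligible quantity that can change from line to line.
\end{definition}

Each proof uses finitely many negligible bounds. We choose $C_0$ last, so that all of them are below any prescribed negative power of $M$. We take $M=(\log L)^4$ whenever the space $\G$ defined below is involved. Larger values of $M$ serve only to prove Proposition \ref{apriori}.

Write $\langle f,g\rangle=\int_\R fg$ and
$$\|h\|_\sharp=\sup_{l\in\Z}\int_l^{l+1}|h(x)|\,dx .$$
The interactions within one side and between the two sides will be
$$\ell_s(x)=\log|2\sinh(x/2)|,\qquad\ell_c(x)=\log(2\cosh(x/2)).$$
Set
$$k(x)=\ell_c''(x)=\frac1{4\cosh^2(x/2)},\qquad \A g(x)=g(x)+\int_0^\infty\frac{2g(x)-g(x+y)-g(x-y)}{4\sinh^2(y/2)}\,dy .$$
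We have $\ell_s(x)=\frac{|x|}2-\sum_{j\ge1}j^{-1}e^{-j|x|}$ and $(4\sinh^2(y/2))^{-1}=\sum_{j\ge1}je^{-jy}$ for $y>0$. Termwise integration shows that $\A g=\ell_s*g''$ for $g\in C^2_c(\R)$. The Fourier multipliers of $\A$ and of convolution with $k$ are
\begin{equation}\label{symbols}
\mathsf a(\omega)=1+\sum_{j\ge1}\frac{2\omega^2}{j^2+\omega^2}=\pi\omega\coth\pi\omega\ge1,\qquad \mathsf k(\omega)=\frac{\pi\omega}{\sinh\pi\omega}=\frac{\mathsf a(\omega)}{\cosh\pi\omega}.
\end{equation}
Splitting the integral that defines $\A$ at $y=1$, we get for bounded $C^2$ functions $g$
\begin{equation}\label{local}
|\A g(x)|+|k*g(x)|\le C\sup_{y\in\R}e^{-|x-y|/2}\big(|g(y)|+|g''(y)|\big).
\end{equation}

The next lemma is our version of the Fourier expansion in \cite{Li,Sh1}.

\begin{lemma}\label{fourier}
Let $\delta_a$ $(a\in\mathcal X)$ and $h_b$ $(b\in\mathcal Y)$ be measurable families of functions on $\R$. Suppose that, uniformly in $a$ and $b$,
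\begin{itemize}
\item $\delta_a$ is supported in $[-M,M]$ and $\|k*\delta_a\|_{L^\infty}$ is negligible;
\item $\|\delta_a\|_\sharp$ and $\|h_b\|_\sharp$ are polynomial.
\end{itemize}
Then $E(a,b)=\langle k*\delta_a,h_b\rangle$ has negligible $[E]_q$.
\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}\chi(x-l)=1$. On $[l-1,l+1]$, expand $\chi(x-l)\,(k*\delta_a)(x)=\sum_{j\in\Z}u_{lj}(a)e^{{\rm i}\pi jx}$. Then
$$E(a,b)=\sum_{l,j}u_{lj}(a)\int_{l-1}^{l+1}e^{{\rm i}\pi jx}h_b(x)\,dx,$$
and each integral is at most $2\|h_b\|_\sharp$ in modulus. We have $|u_{lj}|\le\eps$. Fix an integer $m>2/q$. Every derivative of $k$ is $O(e^{-|x|})$, so integration by parts also gives $|u_{lj}|\le M^C(1+|j|)^{-m}e^{-(|l|-M)_+}$. Take the geometric mean of the two bounds, raise it to the power $q$, and sum over $l$ and $j$.
\end{proof}

\subsection{The space $\G$}

Put $R=\log L-D$ and $I=[-R,R]$. For $j\ge1$ let
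$$\omega_j=\frac{\pi j}{2R},\qquad e_j(x)=R^{-1/2}\sin(\omega_j(x+R))\quad(x\in\R).$$
These are eigenfunctions of $\A$ and of convolution with $k$. Their restrictions to $I$ form an orthonormal basis of $L^2(I)$.

\begin{definition}
Let $\T$ be the real span of the $e_j$ with $\omega_j\le D$. Let
$$\T_0=\{f\in\T: f^{(j)}(\pm R)=0\text{ for }0\le j<10D^2\},\qquad\G=\{f\one_I:f\in\T_0\}.$$
We give $\G$ the Euclidean norm $\|g\|_\A=\langle g,\A g\rangle^{1/2}$ and the corresponding Lebesgue measure. Its closed ball of radius $K$ about $0$ is $\mathcal B(K)$.
\end{definition}

The codimension of $\T_0$ in $\T$ is at most $20D^2$, and $\dim\G\le\dim\T\le RD\le M/2$. The Cauchy--Schwarz inequality gives $\|f^{(j)}\|_{L^\infty}\le D^{j+1}\|f\|_{L^2(I)}$ for $f\in\T$. With \eqref{symbols}, this yields
\begin{equation}\label{norms}
\|g\|_{L^2}\le\|g\|_\A,\qquad\|g\|_{C^3}\le M\|g\|_\A\qquad(g\in\G).
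\end{equation}

\begin{lemma}\label{cutoff}
If $f\in\T_0$ and $g=f\one_I$, then for all $x\in\R$
$$|\A g-\one_I\,\A f|(x)+|k*g-\one_I\,(k*f)|(x)\le\eps\,\|g\|_{L^2}\,e^{-\operatorname{dist}(x,I)/2}.$$
\end{lemma}
\begin{proof}
Assume $\|g\|_{L^2}=1$ and put $r=10D^2$. If $y$ is within $D$ of $R$ or of $-R$, Taylor's formula gives, for $j\le2$,
$$|f^{(j)}(y)|\le\frac{D^{r+1}D^{r-j}}{(r-j)!}\le D^3\Big(\frac{eD^2}{r-j}\Big)^{r-j}\le D^3e^{-D^2}.$$
At all other points $|f^{(j)}(y)|\le D^3$. Now apply \eqref{local} to $f-g$ when $x\in I$, and to $g$ when $x\notin I$.
\end{proof}

If $\|h\|_\sharp<\infty$, define $\Pi h\in\G$ and $h^\perp$ by
$$\langle\Pi h,\A g\rangle=\langle h,\A g\rangle\quad\text{for all }g\in\G,\qquad h^\perp=h-\Pi h .$$
The map $\Pi$ is linear and is the identity on $\G$. By \eqref{local} and \eqref{norms},
\begin{equation}\label{proj}
\|\Pi h\|_\A+\|h^\perp\|_\sharp\le M^C\|h\|_\sharp .
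\end{equation}

\subsection{Entropy of the Gaussian state}

Define $\gamma\in L^2(\G)$ and $\Omega\in L^2(\G\times\G)$ to be the positive unit vectors with
$$\gamma(u)\propto e^{-\frac\beta4\|u\|_\A^2},\qquad\Omega(u,v)\propto\gamma(u)\gamma(v)e^{-\frac\beta2\langle u,k*v\rangle}.$$
The following computation is a finite dimensional form of the one for the free field \cite{CW,Sr}.

\begin{proposition}\label{gauss}
For each fixed $\alpha\in(0,\infty]$ we have $S_\alpha(\Omega)=\frac16(1+\frac1\alpha)\log L+O(D^3)$.
\end{proposition}
\begin{proof}
Let $\kappa_1\ge\kappa_2\ge\cdots>0$ be the eigenvalues of the form $\langle g,k*g\rangle$ relative to $\|g\|_\A^2$ on $\G$. By Lemma \ref{cutoff}, the Rayleigh quotient at $g=\one_I\sum t_je_j$ is
$$\frac{\sum\mathsf k(\omega_j)t_j^2}{\sum\mathsf a(\omega_j)t_j^2}+O(\eps).$$
On the whole of $\T$, this quotient of diagonal forms has the eigenvalues $1/\cosh\pi\omega_j$. Let $d\le20D^2$ be the codimension of $\T_0$. The min-max principle gives
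\begin{equation}\label{interlace}
\frac1{\cosh\pi\omega_{j+d}}-\eps\le\kappa_j\le\frac1{\cosh\pi\omega_j}+\eps,\qquad\text{and so}\quad1-\kappa_1\ge cR^{-2}.
\end{equation}

In an eigenbasis, $\Omega$ is the tensor product of normalized kernels proportional to $\exp(-\frac\beta4(u^2+v^2+2\kappa_juv))$ on $\R^2$. By Mehler's formula, such a kernel with parameter $\kappa$ has the squared singular values $(1-t^2)t^{2n}$, $n\ge0$, where $t=\kappa/(1+\sqrt{1-\kappa^2})$. Entropies add under tensor products. On $[0,1-cR^{-2}]$, the entropy of one factor is H\"older continuous in $\kappa$, with exponent $\min(\alpha,1)$ and a polynomial constant. So the terms $\eps$ in \eqref{interlace} have a negligible total effect.

For $\kappa=1/\cosh\pi\omega$ we have $t=e^{-\pi\omega}$, and the entropy of the factor is
$$s_\alpha(\omega)=\frac{\alpha\log(1-e^{-2\pi\omega})-\log(1-e^{-2\pi\alpha\omega})}{1-\alpha}.$$
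The limiting cases are $s_\infty(\omega)=-\log(1-e^{-2\pi\omega})$ and $s_1(\omega)=s_\infty(\omega)+2\pi\omega/(e^{2\pi\omega}-1)$. In every case $s_\alpha$ is decreasing, $0\le s_\alpha(\omega)\le Ce^{-c\omega}\log(2+1/\omega)$, and
$$\int_0^\infty s_\alpha(\omega)\,d\omega=\frac\pi{12}\Big(1+\frac1\alpha\Big).$$
Comparing sums with integrals, we obtain from \eqref{interlace}
$$\frac{2R}\pi\int_{\omega_{d+1}}^Ds_\alpha-\eps\le S_\alpha(\Omega)\le\frac{2R}\pi\int_0^\infty s_\alpha+\eps .$$
The two sides differ by $O(D^2\log R)+\eps=O(D^3)$, and $R=\log L-D$.
\end{proof}

In particular, by \eqref{renyi},
\begin{equation}\label{omeganorm}
L^{-1}\le\|\Omega\|_\infty\le\|\Omega\|_p\le\|\Omega\|_{q/2}\le L^C .
\end{equation}

\begin{lemma}\label{shift}
For every polynomial $K$ there is a polynomial $K_0$ with the following property. If $\|h\|_\sharp,\|\tilde h\|_\sharp\le K$, then
$$\Omega(u,v)\exp\Big(-\frac\beta2\langle u,k*\tilde h\rangle-\frac\beta2\langle v,k*h\rangle\Big)$$
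is a constant multiple of a translate $\Omega_0(u,v)=\Omega(u-u_0,v-v_0)$, and
$$\|\Omega_0-\one_{\mathcal B(K')\times\mathcal B(K')}\Omega_0\|_q\le e^{-M/5}\qquad\text{for all }K'\ge K_0 .$$
\end{lemma}
\begin{proof}
The linear terms have polynomial norm. Complete the square. By \eqref{interlace}, $u_0$ and $v_0$ have polynomial norm, and we take $K_0$ to exceed this bound by $M^2$. The Gaussian density $\Omega^2$ has dimension at most $M$ and covariance at most $CR^2\le M$. Hence the discarded part of $\Omega_0$ has $L^2$ norm at most $e^{-M/2}$. Its $\|\cdot\|_{q/2}$ is at most $C\|\Omega\|_{q/2}$. The claim follows from \eqref{interp} and \eqref{omeganorm}.
\end{proof}

\section{Decomposition of the circular $\beta$ ensemble along an arc}\label{sec:dec}

\subsection{The functions $F_+$ and $F_-$}

The entropies are invariant under rotations and under exchanging $J$ and $J'$. So we assume $J=(-\theta_0,\theta_0)$ with $0<\theta_0\le\pi/2$. We call $J$ the side $+$ and $J'$ the side $-$. Put
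$$w(\theta)=\frac{\sin((\theta_0+\theta)/2)}{\sin((\theta_0-\theta)/2)},\qquad x(\theta)=\log|w(\theta)| .$$
Then $w=\pm e^x$ on the side $\pm$, and $x$ maps each side diffeomorphically onto $\R$. Differentiation gives $|d\theta/dx|=\sin\theta_0/(\cosh x\pm\cos\theta_0)$. Thus the mean density $\frac N{2\pi}d\theta$ becomes $n_\pm(x)\,dx$, where
\begin{equation}\label{dens}
n_\pm(x)=\frac L{2(\cosh x\pm\cos\theta_0)} .
\end{equation}
Since $w$ is a M\"obius function of $e^{{\rm i}\theta}$, we have $(w(\theta)-w(\tilde\theta))^2=w'(\theta)w'(\tilde\theta)|e^{{\rm i}\theta}-e^{{\rm i}\tilde\theta}|^2$. Therefore
\begin{equation}\label{chord}
\log|e^{{\rm i}\theta}-e^{{\rm i}\tilde\theta}|=\ell(x-\tilde x)+\frac12\log\Big|\frac{d\theta}{dx}\Big|+\frac12\log\Big|\frac{d\tilde\theta}{d\tilde x}\Big|,
\end{equation}
with $\ell=\ell_s$ for points on the same side and $\ell=\ell_c$ otherwise.

This change of coordinates is unitary on each side. From now on $\psi^2$ is the density on $\Sigma\times\Sigma$, where $\Sigma=\Sigma(\R)$, of the pair $(\x,\y)$ of configurations on the sides $+$ and $-$.

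\begin{definition}
For a configuration $\x=\{x_i\}$ on the side $\pm$, set
$$\xi_\x=\sum_i\delta_{x_i}-n_\pm(x)\,dx,\qquad Q_\x=\xi_\x(\R),\qquad h_\x(x)=\xi_\x((-\infty,x])-\frac{Q_\x}2,$$
$$F_\pm(\x)^2=\prod_in_\pm(x_i)^{1-\beta/2}\,\exp\Big(\frac\beta2\iint_{x\ne y}\ell_s(x-y)\,d\xi_\x(x)\,d\xi_\x(y)\Big),\qquad F_\pm>0 .$$
\end{definition}

Call a function $h$ of bounded variation \emph{balanced} if $h(+\infty)=-h(-\infty)$ and $\int|x|\,|dh|<\infty$. Each $h_\x$ is balanced. For balanced $h$ and $\tilde h$ put
$$B(h,\tilde h)=\iint\ell_c(x-y)\,dh(x)\,d\tilde h(y).$$
If $f'\in L^1$ and $f(+\infty)=-f(-\infty)$, then $\int f\,dh=-\langle f',h\rangle$ for balanced $h$, because the boundary terms cancel. The functions $\ell_c'$ and $\ell_s*g'$, for $g\in\G$, are of this kind. Hence, for $\delta$ of bounded variation with compact support and for $g\in\G$,
\begin{equation}\label{parts}
B(\delta,h)=-\langle k*\delta,h\rangle,\qquad\iint\ell_s(x-y)g'(x)\,dx\,dh(y)=-\langle\A g,h\rangle .
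\end{equation}

\begin{lemma}\label{decomp}
Up to a constant factor,
$$\psi(\x,\y)=\one_{\#\x+\#\y=N}\;F_+(\x)\,F_-(\y)\,\exp\Big(\frac\beta2B(h_\x,h_\y)\Big).$$
\end{lemma}
\begin{proof}
Let $\xi=\sum\delta_{\theta_j}-\frac N{2\pi}d\theta$. The uniform measure has zero logarithmic potential on the circle. So $\sum_{i\ne j}\log|e^{{\rm i}\theta_i}-e^{{\rm i}\theta_j}|$ is the integral of \eqref{chord} against $\xi\otimes\xi$ off the diagonal. As $\xi$ has total mass zero, the last two terms of \eqref{chord} contribute $-\sum_j\log|d\theta/dx|(\theta_j)$. Multiply by $\beta/2$, exponentiate, and include the Jacobian $\prod_j|d\theta/dx|(\theta_j)$.
\end{proof}

\begin{definition}
Let $G_\pm(M,K)$ be the set of configurations $\x\subset[-M,M]$ on the side $\pm$ with $\|h_\x\|_\sharp\le K$.

A particle is \emph{outer} if $|x_i|>R_1$. Divide each of the half-lines $\{x>R_1\}$ and $\{x<-R_1\}$ into consecutive intervals of length $e^{-D}$. The \emph{outer label} $\out(\x)$ is the list of the numbers of particles in these intervals.
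\end{definition}

\begin{theorem}\label{prob}
For large $L$ and all $M\ge(\log L)^4$,
\begin{align}
\P\big((\x,\y)\notin G_+(M,M)\times G_-(M,M)\big)&\le\exp(-M^{2/5}),\label{rigid}\\
\sum_{o,o'}\P\big(\out(\x)=o,\ \out(\y)=o'\big)^{q/2}&\le e^{CD}.\label{outer}
\end{align}
\end{theorem}

The proof is in Section \ref{sec:prob}. Everything else in our argument is deterministic.

\subsection{The cells}

\begin{lemma}\label{cells}
Let $K$ be polynomial. In each of the cases below, $G_\pm(M,K)$ has a finite Borel partition into \emph{cells}, on each of which $\#\x$ and $\out(\x)$ are constant, with the stated properties.
\begin{enumerate}
\item For $M\ge(\log L)^4$: at most $\exp(CR_1D^2)$ cells share an outer label, and $\|k*(h_\x-h_{\tilde\x})\|_{L^\infty}\le\eps$ for $\x,\tilde\x$ in one cell.
\item For $M=(\log L)^4$: at most $\exp(CD^3)$ cells share an outer label, and $\|k*(h^\perp_\x-h^\perp_{\tilde\x})\|_{L^\infty}\le\eps$ for $\x,\tilde\x$ in one cell.
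\end{enumerate}
\end{lemma}
\begin{proof}
We attach a record to each configuration, and the cells are the level sets of the record. Each real number in the record will be polynomial and rounded down to a multiple of $e^{-D}$. It then takes at most $e^{CD}$ values.

First record $\#\x$ and $\out(\x)$. Since $h_\x(+\infty)=Q_\x/2$, we have $|Q_\x|\le2K$, so $\#\x$ takes at most $4K+1$ values. We have
\begin{equation}\label{tail}
h_\x(x)=\frac{Q_\x}2-\#\{i:x_i>x\}+\int_x^\infty n_\pm .
\end{equation}
Average this over $[R_1-1,R_1]$, and argue in the same way on the left. This shows that the number of outer particles is polynomial. By \eqref{tail} and its mirror image, two configurations with the same record then satisfy $\int_{|x|>R_1}|h_\x-h_{\tilde\x}|\le\eps$. Note that $h_\x^\perp=h_\x$ on $\{|x|>R_1\}$.

It remains to control $k*w_\x$, where $w_\x$ is the restriction to $[-R_1,R_1]$ of $h_\x$ in the first case and of $h_\x^\perp$ in the second. The norm $\|w_\x\|_{L^1}$ is polynomial, by \eqref{proj} in the second case. So $k*w_\x$ is negligible on $\{|x|\ge R_1+D\}$. It is also analytic and polynomially bounded on the strip $|\operatorname{Im}z|\le2$. By Cauchy's estimates, its rounded Taylor coefficients of orders $0,\dots,D$ at an integer $l$ determine it on $[l-1,l+1]$ up to a negligible error.

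In the first case, record these coefficients for all $|l|\le R_1+D$. There are $O(R_1D)$ of them, and the claim follows.

In the second case, record them only for $R-D\le|l|\le R_1+D$. There are $O(D^2)$ of them, and they control $k*w_\x$ on $\{|x|\ge R-D\}$. The operator $\A$ is invertible on $\T$. Let $\T_1$ be the orthogonal complement of $\A\T_0$ in $\T$ for the inner product of $L^2(I)$, so that $\dim\T_1\le20D^2$. Record also $\int_Iw_\x f$ for $f$ in an orthonormal basis of $\T_1$. There are now at most $\exp(CD^3)$ records for each outer label.

For $f\in\T_0$ we have $\langle h_\x^\perp,\A(f\one_I)\rangle=0$. Lemma \ref{cutoff} therefore gives $|\int_Iw_\x\,\A f|\le\eps\|f\|_{L^2(I)}\le\eps\|\A f\|_{L^2(I)}$. Hence, for $\x,\tilde\x$ in one cell,
\begin{equation}\label{lowmodes}
\Big|\int_I(w_\x-w_{\tilde\x})f\Big|\le\eps\|f\|_{L^2(I)}\qquad\text{for all }f\in\T .
\end{equation}
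The method of images gives
$$\sum_{m\in\Z}\big(k(y-x+4Rm)-k(y+x+2R+4Rm)\big)=\sum_{j\ge1}\mathsf k(\omega_j)e_j(x)e_j(y).$$
Indeed, the left side is smooth and $4R$-periodic in $y$, it is odd about $-R$, and its integral against $e_j$ over $I$ is $k*e_j(x)$.

Let $|x|\le R-D$ and $y\in I$. On the left, the terms other than $k(y-x)$ add up to $O(e^{-D})$. On the right, so do the terms with $\omega_j>D$. Thus $k(x-\cdot)$ is uniformly within $Ce^{-D}$ on $I$ of an element of $\T$ of polynomial norm. Outside $I$ it is at most $e^{-D}$. By \eqref{lowmodes}, $|k*(w_\x-w_{\tilde\x})(x)|\le\eps$.
\end{proof}

\subsection{An initial estimate}

\begin{proposition}\label{apriori}
For every fixed $q\in(0,1]$ and large $L$, $\|\psi\|_q\le\exp((\log L)^{4/3})$.
\end{proposition}
\begin{proof}
For $M\ge(\log L)^4$, let $\psi_M$ be the restriction of $\psi$ to $G_+(M,M)\times G_-(M,M)$. Use the first partition of Lemma \ref{cells} on both sides. Consider a pair of cells whose particle numbers add up to $N$, and fix $(\x_0,\y_0)$ in it. By \eqref{parts},
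$$B(h_\x,h_\y)=B(h_{\x_0},h_{\y_0})-\langle k*(h_\x-h_{\x_0}),h_\y\rangle-\langle k*(h_\y-h_{\y_0}),h_{\x_0}\rangle .$$
Here the two differences are supported in $[-M,M]$, because the particle number is constant on a cell. By Lemmas \ref{fourier} and \ref{decomp}, the restriction $f$ of $\psi$ to this pair is a kernel of rank at most one times $e^E$, with $[E]_q\le\eps$. Lemma \ref{mult}, applied to $E$ and to $-E$, gives $\|f\|_q\le C\|f\|_2$. Moreover $\|f\|_2^2$ is at most the probability of the two outer labels. Summing over the pairs with \eqref{outer}, we get
\begin{equation}\label{crude}
\|\psi_M\|_q\le\exp(CR_1D^2)\le\exp(M^{0.3}).
\end{equation}

This holds for every fixed $q$, so also for $q/2$. By \eqref{rigid} and \eqref{interp},
$$\|\psi_{2M}-\psi_M\|_q\le C\exp\big(\tfrac12(2M)^{0.3}-\tfrac14M^{2/5}\big)\le\exp(-M^{1/3}).$$
Also $\psi_M\to\psi$ in $L^2$ as $M\to\infty$. Sum the $q$-th powers over $M=2^j(\log L)^4$, $j\ge0$, and use \eqref{crude} for the initial term.
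\end{proof}

\subsection{The change of variables on one side}

In this subsection $M=(\log L)^4$. We fix a side and drop the subscript $\pm$.

Let $g\in\G$ have polynomial norm. Define $\phi_g$ by
$$\int_x^{\phi_g(x)}n(y)\,dy=g(x).$$
Thus $\phi_g(x)$ is obtained by following the vector field $1/n$ from $x$ for the time $g(x)$. By \eqref{dens}, the function $1/n$ and its first four derivatives are $O(e^{-D})$ on $[-R-1,R+1]$, uniformly in $\theta_0$. By \eqref{norms}, $\|g\|_{C^3}$ is polynomial. It follows that $\phi_g$ is well defined, equals the identity outside $I$, and is within $\eps$ of the identity in $C^3$. So it is an increasing diffeomorphism, and its inverse $T_g$ has the same properties.

We let $T_g$ act on a configuration particle by particle. The Jacobian is $\mathcal J_g(\x)=\prod_iT_g'(x_i)$. The identity $(n\circ\phi_g)\phi_g'=n+g'$ says that $T_g$ pushes $n\,dx$ forward to $(n+g')\,dx$. Hence
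\begin{equation}\label{push}
\xi_{T_g\x}=(T_g)_*\xi_\x+g'\,dx,\qquad h_{T_g\x}=h_\x\circ\phi_g+g .
\end{equation}

\begin{lemma}\label{transport}
Let $K$ be polynomial, $g\in\mathcal B(K)$ and $\x\in G(M,K)$. Put $h=h_\x$ and $\zeta=h\circ\phi_g-h$. Then:
\begin{enumerate}
\item $\zeta$ is supported in $I$, $\|\zeta\|_\sharp\le CK$, and $\|k*\zeta\|_{L^\infty}+\|\Pi\zeta\|_\A\le\eps$;
\item $\displaystyle\log\frac{F(T_g\x)^2\mathcal J_g(\x)}{F(\x)^2}=-\frac\beta2\big(\|\Pi h+g\|_\A^2-\|\Pi h\|_\A^2\big)+O(\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $T=T_g$. The first two claims about $\zeta$ follow from the properties of $\phi_g$. For $f\in C^1$,
$$|\langle f,\zeta\rangle|=\Big|\int_I\big(f(Tx)T'(x)-f(x)\big)h(x)\,dx\Big|\le\eps\|f\|_{C^1}.$$
Take $f=k(x-\cdot)$, and then $f=\A\tilde g$ with $\tilde g\in\mathcal B(1)$. In the latter case $\|f\|_{C^1}\le CM$ by \eqref{local} and \eqref{norms}. This proves the first statement.

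For the second, put
$$W(x,y)=\log\frac{\sinh((Tx-Ty)/2)}{\sinh((x-y)/2)},\qquad W(x,x)=\log T'(x).$$
By \eqref{push} and \eqref{parts}, the logarithm in the statement equals
\begin{equation}\label{exact}
\Big(1-\frac\beta2\Big)\sum_i\log\frac{n(Tx_i)T'(x_i)}{n(x_i)}+\frac\beta2\iint W\,d\xi_\x\,d\xi_\x-\beta\langle h+\zeta,\A g\rangle-\frac\beta2\|g\|_\A^2,
\end{equation}
where the double integral includes the diagonal. The last two terms give the required expression, since $\langle\zeta,\A g\rangle=O(\eps)$. We show that the first two terms are negligible.

Let $f=\log(1+g'/n)$. It is supported in $I$ and $\|f\|_{C^1}\le\eps$. The sum in \eqref{exact} is
$$-\sum_if(Tx_i)=-\int fn+\langle f',h_{T\x}\rangle .$$
The last term is negligible. So is $\int fn=\int g'+O(\int g'^2/n)$, because $\int g'=0$.

As $y\to\pm\infty$, $W(x,y)$ tends to $\mp\frac12(Tx-x)$. As $x\to\pm\infty$, $\partial_yW(x,y)$ tends to $\mp\frac12(T'(y)-1)$. Since $h$ is balanced, we can integrate by parts twice without boundary terms:
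$$\iint W\,d\xi_\x\,d\xi_\x=\iint\partial_x\partial_yW(x,y)\,h(x)h(y)\,dx\,dy .$$
The kernel vanishes unless $x$ or $y$ lies in $I$. For $|x-y|\ge1$ it equals
$$\frac{T'(x)T'(y)}{4\sinh^2((Tx-Ty)/2)}-\frac1{4\sinh^2((x-y)/2)}=O(\eps e^{-|x-y|}).$$
For $|x-y|\le1$ it is $O(\eps)$. To see this, use the smooth function $\varsigma(z)=\log\frac{\sinh(z/2)}{z/2}$ to write
$$W(x,y)=\log\int_0^1T'(y+t(x-y))\,dt+\varsigma(Tx-Ty)-\varsigma(x-y),$$
and recall that $T$ is within $\eps$ of the identity in $C^3$. So the double integral is $O(\eps RK^2)$, which is negligible.
\end{proof}

We can now exchange $\Pi h_\x$ with an auxiliary variable $u\in\G$. For polynomial $K$ and $K'$, define on $\mathcal D=G(M,K)\times\mathcal B(K')$
$$\Phi(\x,u)=\big(T_g\x,\ \Pi h_{T_g\x}-g\big),\qquad\mathcal J(\x,u)=\mathcal J_g(\x),\qquad\text{where }g=u-\Pi h_\x .$$

\begin{proposition}\label{swap}
The map $\Phi$ has the following properties.
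\begin{enumerate}
\item It is injective, and $f\mapsto\mathcal J^{1/2}\,f\circ\Phi$ is unitary from $L^2(\Phi(\mathcal D))$ onto $L^2(\mathcal D)$.
\item If $(\x^*,t)=\Phi(\x,u)$, then $\x^*$ has the same particle number and outer label as $\x$, and
$$h_{\x^*}=h_\x^\perp+u+\zeta,\qquad F(\x^*)\,\gamma(t)\,\mathcal J(\x,u)^{1/2}=F(\x)\,\gamma(u)\,e^{O(\eps)} .$$
Here $\zeta$ is supported in $I$, $\|\zeta\|_\sharp$ is polynomial and $\|k*\zeta\|_{L^\infty}\le\eps$.
\item There is a constant $C_1$, independent of $C_0$, such that $\Phi(\mathcal D)\supset G(M,M)\times\mathcal B(M)$ whenever $K,K'\ge M^{C_1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\Phi$ is the composition of
$$(\x,u)\mapsto(\x,u-\Pi h_\x),\qquad(\x,g)\mapsto(T_g\x,g),\qquad(\x,g)\mapsto(\x,\Pi h_\x-g).$$
Each is injective. By Fubini's theorem, the first and third preserve the measure and the second has Jacobian $\mathcal J_g(\x)$. This proves the first statement.

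By \eqref{proj}, $g$ has polynomial norm, so Lemma \ref{transport} applies. The map $T_g$ preserves $I$ and fixes every point outside it. By \eqref{push}, $h_{\x^*}=h_\x+\zeta+g=h_\x^\perp+u+\zeta$, and so $t=\Pi h_\x+\Pi\zeta$. Hence $\gamma(t)=\gamma(\Pi h_\x)e^{O(\eps)}$. Lemma \ref{transport} also gives
$$F(\x^*)\mathcal J^{1/2}=F(\x)\,\frac{\gamma(u)}{\gamma(\Pi h_\x)}\,e^{O(\eps)} .$$
This proves the second statement.

Finally, let $(\x^*,t)\in G(M,M)\times\mathcal B(M)$. Put $g=\Pi h_{\x^*}-t$, $\x=\phi_g\x^*$ and $u=g+\Pi h_\x$. Then $h_\x=(h_{\x^*}-g)\circ T_g$. By \eqref{norms} and \eqref{proj}, the norms $\|g\|_\A$, $\|h_\x\|_\sharp$ and $\|u\|_\A$ are at most $M^{C_1}$ for a suitable $C_1$. So $(\x,u)\in\mathcal D$, and its image is $(\x^*,t)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix $\alpha$, and set $q=\min(1,2\alpha)$ and $M=(\log L)^4$. Take $K=M^{C_1}$. By \eqref{proj}, $\|h_\x^\perp\|_\sharp$ has a polynomial bound on $G_\pm(M,K)$. Let $K_0$ be given by Lemma \ref{shift} for this bound, and take $K'=\max(K,K_0)$. This determines $\mathcal D_\pm$ and $\Phi_\pm$. The exponents in $K$ and $K'$ do not depend on $C_0$, which is chosen afterwards.

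The kernel
$$\Psi\big((\x,t),(\y,t')\big)=\psi(\x,\y)\,\gamma(t)\,\gamma(t')$$
has the same nonzero singular values as $\psi$. Let $\Psi'$ be its restriction to $\Phi_+(\mathcal D_+)\times\Phi_-(\mathcal D_-)$. The density $\gamma^2$ has mass at most $e^{-M}$ outside $\mathcal B(M)$. By \eqref{rigid} and the third statement of Proposition \ref{swap}, $\|\Psi-\Psi'\|_2^2\le3\exp(-M^{2/5})$. By Proposition \ref{apriori}, $\|\Psi-\Psi'\|_{q/2}\le C\exp(M^{1/3})$. Hence \eqref{interp} gives
\begin{equation}\label{trunc}
\|\Psi-\Psi'\|_q\le\exp(-M^{2/5}/5)\le L^{-10}.
\end{equation}

Let $f$ be the kernel on $\mathcal D_+\times\mathcal D_-$ obtained from $\Psi'/\|\Psi'\|_2$ by applying the unitary map of Proposition \ref{swap} in each variable. Partition $\mathcal D_\pm$ into the products of $\mathcal B(K')$ with the cells from the second case of Lemma \ref{cells}. We use the notation $f_{ij},\pi_{ij},\hat f_{ij},\Lambda$ of Lemma \ref{blocks}.

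The maps $\Phi_\pm$ preserve outer labels. So $\pi_{ij}$ is at most twice the probability of the outer labels of the two cells. Lemma \ref{cells} and \eqref{outer} give
\begin{equation}\label{Lambda}
1\le\Lambda\le\exp(CD^3).
\end{equation}

\begin{lemma}\label{oneblock}
If $\pi_{ij}>0$, then
$$\tfrac12\|\Omega\|_p\le\|\hat f_{ij}\|_p\le2\|\Omega\|_p\quad(q\le p\le\infty),\qquad|S_1(\hat f_{ij})-S_1(\Omega)|\le1 .$$
\end{lemma}
\begin{proof}
The particle numbers of the two cells add up to $N$. Fix configurations $\x_0$ and $\y_0$ in them, and put $h_+=h_{\x_0}^\perp$ and $h_-=h_{\y_0}^\perp$. For $((\x,u),(\y,v))$ in the block, let $\x^*$ and $\y^*$ be the first components of $\Phi_+(\x,u)$ and $\Phi_-(\y,v)$. By Proposition \ref{swap},
$$h_{\x^*}=h_++u+\delta_+,\qquad h_{\y^*}=h_-+v+\delta_-,$$
where $\delta_+=h_\x^\perp-h_{\x_0}^\perp+\zeta$ depends only on $(\x,u)$, and $\delta_-$ is defined in the same way from $(\y,v)$. The functions $\delta_\pm$ are supported in $[-M,M]$ and have polynomial $\|\cdot\|_\sharp$. By Lemma \ref{cells}, $\|k*\delta_\pm\|_{L^\infty}\le\eps$. Now \eqref{parts} gives
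\begin{align*}
B(h_{\x^*},h_{\y^*})={}&B(h_+,h_-)-\langle u,k*v\rangle-\langle u,k*h_-\rangle-\langle v,k*h_+\rangle\\
&-\langle k*\delta_+,h_{\y^*}\rangle-\langle k*\delta_-,h_++u\rangle .
\end{align*}
By Lemma \ref{fourier}, the second line has negligible $[\cdot]_q$. So do the two errors $O(\eps)$ in Proposition \ref{swap}, since each depends on one side only. Lemmas \ref{decomp} and \ref{shift} then show that $f_{ij}$ is a positive multiple of
$$f_0=F_+(\x)\,F_-(\y)\,\Omega_0(u,v)\,\one_{u,v\in\mathcal B(K')}\,e^E,\qquad[E]_q\le\eps .$$
Here $\Omega_0$ is a translate of $\Omega$, and $F_\pm$ are restricted to the two cells. These restrictions are nonzero and square integrable, because $0<\pi_{ij}\le1$ and $E$ is bounded. We rescale them to have $L^2$ norm one.

The kernel $f_1=F_+(\x)F_-(\y)\Omega_0(u,v)$, with $u$ and $v$ ranging over all of $\G$, has the same nonzero singular values as $\Omega$. By Lemmas \ref{mult} and \ref{shift},
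$$\|f_0-f_1\|_p^q\le\eps\|\Omega\|_p^q+e^{-qM/5}.$$
In view of \eqref{omeganorm}, a large enough $C_0$ gives $\|f_0-f_1\|_p\le M^{-1}\|\Omega\|_p$ for all $p\ge q$. The case $p=2$ shows that $\|f_0\|_2$ is within $1/M$ of $1$. Since $\hat f_{ij}=f_0/\|f_0\|_2$, the first claim follows.

We also get $\|\hat f_{ij}-f_1\|_2\le2/M$, and both kernels have trace norm at most $2L^C$. Lemma \ref{cont} bounds the difference of their entropies by $CM^{-1}\log L\le1$.
\end{proof}

\subsection{The R\'enyi entropies}

Lemma \ref{blocks}, Lemma \ref{oneblock} and \eqref{Lambda} give
\begin{equation}\label{compare}
\big|\log\|f\|_p-\log\|\Omega\|_p\big|\le CD^3\qquad(q\le p\le\infty).
\end{equation}
In particular $\|f\|_p\ge L^{-2}$, by \eqref{omeganorm}. We have $\|\Psi'\|_p=\|\Psi'\|_2\|f\|_p$ and $\|\Psi\|_p=\|\psi\|_p$. So \eqref{trunc} implies $\frac12\|f\|_p\le\|\psi\|_p\le2\|f\|_p$, and \eqref{compare} also holds with $\psi$ in place of $f$.

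If $\alpha\ne1$, take $p=2\alpha$. By \eqref{renyi} and Proposition \ref{gauss},
$$S_\alpha(J)=S_\alpha(\Omega)+O(D^3)=\frac16\Big(1+\frac1\alpha\Big)\log L+O(D^3).$$
Since $D=O(\log\log L)$, this proves Theorem \ref{main} for $\alpha\ne1$.

\subsection{The von Neumann entropy}

Let $\alpha=1$. Lemma \ref{blocks}, Lemma \ref{oneblock} and \eqref{Lambda} give $|S_1(f)-S_1(\Omega)|\le CD^3$. By \eqref{trunc}, the unit kernels $\Psi$ and $\Psi'/\|\Psi'\|_2$ are within $2L^{-10}$ in $L^2$. By \eqref{omeganorm} and the case $p=1$ of \eqref{compare}, for $f$ and for $\psi$, their trace norms are at most $L^C$. Lemma \ref{cont} gives $|S_1(J)-S_1(f)|\le1$. With Proposition \ref{gauss} we conclude that
$$S_1(J)=\frac13\log L+O((\log\log L)^3).$$
This finishes the proof of Theorem \ref{main}. \qed

\section{Rigidity and overcrowding: the proof of Theorem \ref{prob}}\label{sec:prob}

For an arc $U$, let $\mathcal N(U)$ be the number of particles in $U$. Put
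$$\Delta(U)=\mathcal N(U)-\frac{N|U|}{2\pi},\qquad\sigma(U)=\sqrt{\log(2+N|U|)}.$$
We use three known results.

\begin{theorem}[Theorem 1 of \cite{NV}]\label{NV}
There is $C$, depending only on $\beta$, such that $\E[\Delta(U)^2]\le C\sigma(U)^2$ for all $N$ and $U$.
\end{theorem}

The second is a special case of Borell's lemma \cite{Bo}. If a real random variable $Y$ has a log-concave density and $\P(|Y|\le a)\ge\frac34$, then $\P(|Y|>ta)\le3^{-(t+1)/2}$ for all $t\ge1$.

The third is a pair of consequences of Selberg's integral (see \cite{KS} and \cite{Fo}). Put $\nu=\beta/2$. Let $Z_n$ be the integral of $\prod_{i<j}|e^{{\rm i}\theta_i}-e^{{\rm i}\theta_j}|^\beta$ over $[0,2\pi]^n$, and let $P_n(z)=\prod_j(z-e^{{\rm i}\theta_j})$ for the ensemble with $n$ particles. Then, for $s\ge0$,
\begin{equation}\label{selberg}
Z_n=(2\pi)^n\frac{\Gamma(1+n\nu)}{\Gamma(1+\nu)^n},\qquad\E|P_n(1)|^{2s}=\prod_{j=0}^{n-1}\frac{\Gamma(1+j\nu)\,\Gamma(1+j\nu+2s)}{\Gamma(1+j\nu+s)^2}.
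\end{equation}

Log-concavity upgrades Theorem \ref{NV} to all moments. For a related use of it, see \cite{Johnston}.

\begin{lemma}\label{moments}
For all arcs $U$ and all $m\ge1$, $(\E|\Delta(U)|^m)^{1/m}\le Cm^2\sigma(U)$.
\end{lemma}
\begin{proof}
Let $0<u_1<\cdots<u_N<N$ be the angles in $(0,2\pi)$, multiplied by $N/2\pi$. Their joint density is log-concave, because $\log\sin$ is concave on $(0,\pi)$. By Pr\'ekopa's theorem, each $u_j$ has a log-concave density.

Theorem \ref{NV} and Chebyshev's inequality give $\P(|u_j-j|>t)\le Ct^{-2}\log(2+j+t)$. This is at most $\frac14$ when $t$ is a large multiple of $\sqrt{\log(2+j)}$. Borell's lemma then gives
$$\P(|u_j-j|>t)\le C\exp\big(-ct/\sqrt{\log(2+j)}\big)\qquad(t\ge0).$$

By rotation invariance, assume that $U$ corresponds to $0<u<s$. If $|\Delta(U)|>t$, then $|u_j-j|>t-1$ for one of the indices $j=\lceil s\pm t\rceil$ that lie in $[1,N]$. For $\tau\ge1$ we have $\log(3+s+\tau\sigma(U))\le C\tau\sigma(U)^2$. Taking $t=\tau\sigma(U)$, we get $\P(|\Delta(U)|>\tau\sigma(U))\le Ce^{-c\sqrt\tau}$. Integrating this tail proves the lemma.
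\end{proof}

\begin{lemma}\label{crowd}
If $N|U|\le1$ and $m\ge1$, then $\P(\mathcal N(U)\ge m)\le\big(C(N|U|)^{\min(1,\nu)}\big)^{m^2}$.
\end{lemma}
\begin{proof}
We may assume $m\le N$. Choose $m$ particles to lie in $U$ and integrate out the others. H\"older's inequality and rotation invariance give
$$\P(\mathcal N(U)\ge m)\le N^m\,\frac{Z_{N-m}}{Z_N}\,|U|^{m+\nu m(m-1)}\,\E|P_{N-m}(1)|^{2\nu m}.$$
The function $\log\Gamma(1+x)$ is convex and vanishes at $0$, and $\Gamma(1+x)\ge(x/e)^x$. So \eqref{selberg} gives
$$Z_{N-m}/Z_N\le C^m\Gamma(1+N\nu)^{-m/N}\le C^mN^{-\nu m}.$$
Next, $(\log\Gamma)''(x)\le x^{-1}+x^{-2}$. By \eqref{selberg} again,
$$\log\E|P_{N-m}(1)|^{2\nu m}\le\nu^2m^2\sum_{j=0}^{N-1}\Big(\frac1{1+j\nu}+\frac1{(1+j\nu)^2}\Big)\le\nu m^2\log N+Cm^2 .$$
The probability is therefore at most $C^{m^2}(N|U|)^{m+\nu m(m-1)}$. The last exponent is at least $\min(1,\nu)m^2$.
\end{proof}

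\begin{proof}[Proof of Theorem \ref{prob}]
We first prove \eqref{rigid}. Let $h$ be $h_\x$ or $h_\y$. We have $|Q_\x|=|Q_\y|=|\Delta(J)|$, and $N|J|\le CL$ because $\theta_0\le\pi/2$. For $x\ne0$, let $U_x$ be the arc of the relevant side that corresponds to $(x,\infty)$ if $x>0$, and to $(-\infty,x]$ if $x<0$. Then
\begin{equation}\label{hbound}
|h(x)|\le\tfrac12|\Delta(J)|+|\Delta(U_x)| .
\end{equation}
By \eqref{dens}, $n_\pm(y)\le L/y^2$, so $N|U_x|\le2\pi L/|x|$. Lemma \ref{moments} and Minkowski's inequality show that the $L^m(\P)$ norms of $\Delta(J)$ and of each $\int_l^{l+1}|h|$ are at most $Cm^2\sqrt{\log L}\le Cm^2M^{1/8}$. Take $m=cM^{7/16}$ with $c$ small. By Markov's inequality, each of these variables exceeds $M$ in modulus with probability at most $\exp(-cM^{7/16})$.

Take a union bound over $\Delta(J)$ and over $|l|\le M+2$. With probability at least $1-CLe^{-M}$, all particles lie in $[-M,M]$. On that event, \eqref{hbound} gives $|h(x)|\le\frac12|\Delta(J)|+1$ for $|x|>M$, which takes care of the remaining $l$. Since $7/16>2/5$, we obtain \eqref{rigid}.

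We turn to \eqref{outer}. The outer particles of the two sides lie in two arcs $U$, one around each endpoint of $J$, with $N|U|\le Ce^{-D}$. If there are $m\ge1$ of them in total, one of these arcs contains at least $m/2$. By Lemma \ref{crowd}, this has probability at most $e^{-cDm^2}$. Also, for $j\ge1$, the probability that some particle has $|x|\ge R_1+j-1$ is at most $Ce^{-j}$.

Consider the pairs of outer labels with $m\ge1$ particles in total whose farthest occupied interval has distance from the origin in $[R_1+j-1,R_1+j)$. There are at most $(8je^D)^m$ such pairs. Each has probability at most the geometric mean of the two bounds above. Counting also the empty labels, we bound the sum in \eqref{outer} by
$$1+C\sum_{m,j\ge1}(8je^D)^m\,e^{-cqDm^2/4-qj/4}\le1+\sum_{m\ge1}(Cme^D)^m\,e^{-cqDm^2/4}\le e^{CD}.\qedhere$$
\end{proof}

\end{document}
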